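# The Rate 1/n for Quadratic Forms of Weakly Dependent Functional Time Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gaussian approximation of quadratic forms of sums of weakly dependent, Hilbert space valued random elements is investigated. The Kolmogorov error is shown to be of the optimal order $1/n$, which extends the theorem of Bentkus and Götze from independent observations to time series. The result requires slightly more than four moments, polynomially decaying dependence and sufficiently many nonzero eigenvalues. No Cramér condition is imposed. Nondegeneracy is used only for a leading, finite dimensional part of the form, and the remainder is retained. As an application, two-sided fixed-$b$ and self-normalized tests for a mean are shown to have level error $O(1/n)$ for non-Gaussian time series, and the non-Gaussian terms of this order are identified. A Gaussian bootstrap whose leading part is corrected for these terms has error $o_P(1/n)$.

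*MSC:* Primary 60F05, 62E20; secondary 62M10, 62F40.

*Keywords:* Quadratic form, Edgeworth expansion, physical dependence, fixed-$b$ asymptotics, bootstrap.

## 1. Introduction

Many tests for time series reject when a quadratic form of a normalized sum is large. Examples are $L^2$ tests for the mean or the autocovariance operators of a functional time series, and Cramér–von Mises tests. Two-sided $t$-tests studentized by a kernel estimator of the long-run variance are also of this type. Critical values are taken from a Gaussian limit, so the level of such a test depends on the accuracy of the central limit theorem for quadratic forms.

For independent summands this accuracy is well understood. Götze [9] obtained the rate $n^{-1+\epsilon}$. Bentkus and Götze [2, 3] proved the optimal rate $1/n$, without any smoothness assumption on the distribution. Götze and Zaitsev [11] reduced the required dimension to five, and bounds in terms of the effective dimension are given in [19].

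Much less is known under dependence. The expansions of Götze and Hipp [10] concern finite dimensions and need exponential mixing and a conditional Cramér condition. For balls in Hilbert space, the bounds of Tikhomirov [24] and Jirak [14] do not go beyond $n^{-1/2}$. For nonlinear processes with geometrically decaying dependence, the rate in [14] is $(\log n/n)^{1/2}$. See [5] for related results in Banach spaces. To our knowledge, whether the Bentkus–Götze rate holds for general weakly dependent processes has remained open.

The same gap appears in robust inference for a mean. The fixed-$b$ approximation of Kiefer and Vogelsang [16] is commonly justified by its level error of order $1/n$. This order has been established for Gaussian observations, up to a logarithm by Jansson [12], and then in [23, 26]. The extension in [6] also assumes Gaussianity. For non-Gaussian linear processes, Gonçalves and Vogelsang [8] obtain a bound that is slower than $n^{-1/2}$. The non-Gaussian results in [15, 18] concern small bandwidths. Zhang and Shao [26] pose the removal of Gaussianity as a problem, and they conjecture that their higher order terms reappear in the general expansion.

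There are two obstacles. First, the sum cannot be replaced by a projection of fixed dimension, because the resulting error does not vanish. Second, the standard way to create independence is to condition on the gaps between blocks. The gaps must grow with $n$, and with blocks of a single length the argument of Bentkus and Götze then loses a factor equal to the gap length.

In this paper the first obstacle is handled in a way that resembles the functional bootstrap of Rademacher, Kreiss and Paparoditis [20], on which the bootstrap of Section 3.3 is modeled. A Gaussian surrogate reproduces the whole second order structure, and higher order structure enters as a correction. Any operation that needs nondegeneracy is confined to a leading $m$-dimensional part, while the remainder is kept. The second obstacle is removed by placing blocks of several different lengths within one conditioning. The results are as follows.

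1. Quadratic forms of weakly dependent, possibly nonstationary arrays admit a Gaussian approximation with error $O(1/n)$. The constant is dimension free (Theorem 4.3).
2. For stationary functional time series the rate is $1/n$ for centered balls, which is optimal, and $n^{-1/2}$ for shifted balls (Corollary 4.4).
3. Under an irrationality condition, a two-term expansion holds with remainder $o(1/n)$ (Theorem 4.5).
4. Two-sided fixed-$b$ tests have level error $O(1/n)$ for non-Gaussian data, lattice valued data included. The conjecture of [26] holds for these tests (Theorem 4.6(i), (ii)).
5. A Gaussian bootstrap with a corrected leading part has error $o_P(1/n)$ for these tests (Theorem 4.6(iii)).

Section 2 introduces the setting. Section 3 describes the method and the bootstrap algorithm. Section 4 states the assumptions and results, and Section 5 discusses their scope. All proofs are in Section 6.

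## 2. Statistical Inference Based on Quadratic Forms

Let $\mathcal H$ be a real separable Hilbert space with norm $|\cdot|$, and write $\|V\|_p=(E|V|^p)^{1/p}$. The operator, Hilbert–Schmidt and nuclear norms are $\|\cdot\|_{\mathcal L}$, $\|\cdot\|_{HS}$ and $\|\cdot\|_N$. The $m$-th largest singular value of an operator is $\lambda_m(\cdot)$.

Tensors of order $j$ carry the projective norm, again written $|\cdot|$, which for $j=2$ is the nuclear norm. The value of a derivative $D^jf(x)$ at a tensor $P$ is $D^jf(x)[P]$. We put $\|f\|_{(k)}=\max_{j\le k}\sup_x\|D^jf(x)\|$. The cumulant tensors $\kappa_j(V)$ are obtained from the moments $EV^{\otimes i}$ by the usual formulas.

Let $\varepsilon_i$, $i\in\mathbb Z$, be i.i.d. innovations with independent copies $\varepsilon_i'$. For a function $V$ of the innovations, $\Delta_iV$ is $V$ minus its value after $\varepsilon_i$ is replaced by $\varepsilon_i'$. Let $Y_1,\dots,Y_n$ be centered $\mathcal H$-valued functions of the innovations, which may depend on $n$. Put
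$$W=\sum_{t=1}^nY_t,\qquad S=n^{-1/2}W,\qquad Q(x)=\langle Bx,x\rangle+\langle\beta,x\rangle ,$$
where $B$ is bounded and self-adjoint and $\beta\in\mathcal H$. Let $Z$ be centered Gaussian with covariance $\Sigma=\operatorname{Cov}(S)$. By a stationary process we mean one of the form $X_t=G(\varepsilon_{t+j},j\in\mathbb Z)$.

**Example 1.** For stationary $X_t$, take $Y_t=X_t-EX_t$ and $Q(x)=|x|^2$. This is the $L^2$ statistic for a functional mean. Replacing $X_t$ by $X_{t+h}\otimes X_t$ gives statistics for autocovariance operators. Indicator functions give Cramér–von Mises statistics.

**Example 2.** Let $X_t$ be real and stationary, with mean $\mu$, autocovariances $\gamma(h)$ and $\sigma^2=\sum_h\gamma(h)>0$. For a positive definite kernel $k$ and fixed $b\in(0,1]$, let
$$T_n=\frac{\sqrt n(\bar X-\mu)}{\sqrt{v_n}},\qquad v_n=\frac1n\sum_{s,t=1}^nk\Big(\frac{s-t}{bn}\Big)(X_s-\bar X)(X_t-\bar X).$$
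The event $|T_n|\le x$ is read as $n(\bar X-\mu)^2\le x^2v_n$. The Bartlett kernel with $b=1$ gives, up to a constant, the self-normalized statistic of [22].

Choose a Hilbert space $\mathcal H_0$ and $g:[0,1]\to\mathcal H_0$ with $\langle g(s),g(t)\rangle=k((s-t)/b)$. In $\mathcal H=\mathbb R\oplus\mathcal H_0$ put
$$A_{n,t}=\Big(1,\ g(t/n)-\frac1n\sum_{s=1}^ng(s/n)\Big),\qquad A(s)=\Big(1,\ g(s)-\int_0^1g\Big).$$
With $Y_t=(X_t-\mu)A_{n,t}/\sigma$ and $B_y=\operatorname{diag}(y,-\mathrm{Id})$,
$$\{|T_n|\le x\}=\{\langle B_yS,S\rangle\le0\},\qquad y=x^{-2}.\tag{2.1}$$
The fixed-$b$ limit is $T_\infty=\mathbb B(1)/\sqrt v$, where $\mathbb B$ is a Brownian motion and $v=|\int_0^1(g-\int g)\,d\mathbb B|^2$.

We next define the approximating functions. Let $\mathcal D_jf=D^jf[\kappa_j(S)]/j!$ and $f_t=e^{itQ}$, and put
$$\widehat F_0(t)=Ef_t(Z),\qquad \widehat F_1(t)=E\mathcal D_3f_t(Z),\qquad \widehat F_2(t)=E\big(\mathcal D_4+\tfrac12\mathcal D_3^2\big)f_t(Z).$$
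The corresponding functions are $F_0(x)=P(Q(Z)\le x)$ and
$$F_j(x)=\frac i{2\pi}\int e^{-itx}\widehat F_j(t)\frac{dt}t,\qquad j=1,2.\tag{2.2}$$
If $\beta=0$, then $\mathcal D_3f_t$ is odd, and so $F_1=0$.

## 3. The Method

### 3.1. Preliminaries

For $\ell\ge0$ let $Y_t^{[\ell]}=E(Y_t\mid\varepsilon_{t-\ell},\dots,\varepsilon_{t+\ell})$, and define $W^{[\ell]}$ and $S^{[\ell]}$ accordingly.

For covariance operators $\Sigma_1,\Sigma_2$, the size of the leading $m$-dimensional part of the form is measured by
$$\lambda_m(\Sigma_1,\Sigma_2):=\lambda_m\big(\Sigma_1^{1/2}B\Sigma_2^{1/2}\big).\tag{3.1}$$
This quantity is nondecreasing in each argument, since $\Sigma_1\le\Sigma_1'$ implies $\Sigma_1^{1/2}=R\,\Sigma_1'^{1/2}$ for a contraction $R$. It is uniformly continuous on bounded sets, since $\|\Sigma_1^{1/2}-\Sigma_1'^{1/2}\|_{\mathcal L}\le\|\Sigma_1-\Sigma_1'\|_{\mathcal L}^{1/2}$.

### 3.2. The core building blocks

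The rate $1/n$ requires control of $Ef_t(S)$ for $|t|$ up to order $n$. The argument has three parts.

The first part treats $|t|$ up to a small power of $n$. The range of dependence is doubled step by step, and a cumulant expansion in the spirit of [1, 21] bounds the *change* of the Edgeworth remainder at each step. These changes are summable, so no factor is lost.

The second part treats larger $|t|$. As in [10, 13], we condition on all innovations outside well separated intervals. The exchange argument of [2] then bounds a product of two values of the conditional characteristic function. A family of $N$ intervals of length $d$ is useful when the two frequencies differ by an amount between $n/(Nd)$ and $n/d$. Long intervals therefore show that peaks of the characteristic function are narrow, and short intervals show that they are far apart. We use all the required lengths at once. Here only the leading $m$ singular directions are used, and the remainder is handled by positivity.

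The third part integrates the resulting inequality over level sets, following [2].

### 3.3. The bootstrap algorithm

In Example 2, the higher cumulants enter $F_2$ asymptotically only through
$$\rho_j=\sigma^{-j}\lim_{n\to\infty}n^{-1}\kappa_j(X_1+\dots+X_n),\qquad j=3,4.$$
The following algorithm adds them to a Gaussian bootstrap of the kind proposed in [26]. Let $L=\lceil\log n\rceil$.

**Step 1.** Compute $\hat s(\omega)=\sum_{|h|\le L}\hat\gamma(h)e^{-ih\omega}$ from the sample autocovariances. If $\hat s$ is not strictly positive, replace it by $1$. Let $\hat\sigma^2=\hat s(0)$, and let $\hat\psi_j$ be the Fourier coefficients of $\hat s^{1/2}$.

**Step 2.** Let $\hat\rho_j$ be the $j$-th cumulant of the empirical distribution of the subsample sums $X_t+\dots+X_{t+L-1}$, divided by $L\hat\sigma^j$.

**Step 3.** Put $r=\lceil1+|\hat\rho_4|+\hat\rho_3^2\rceil$, $m_3=\hat\rho_3/\sqrt r$ and $m_4=3+\hat\rho_4/r$. Let $z_+,z_-$ be the roots of $z^2-m_3z-(m_4-m_3^2)$. Generate i.i.d. variables $\xi_i^\circ$ that equal $z_\pm$ with probability $1/\{z_\pm(z_\pm-z_\mp)\}$ and are zero otherwise.

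**Step 4.** Independently generate standard Gaussian white noise $e_t$, $t\in\mathbb Z$. Divide it into consecutive blocks of length $r$, with means $\bar e_i$. For $t$ in block $i$ put
$$e_t^\circ=r^{-1/2}\xi_i^\circ+(e_t-\bar e_i).$$

**Step 5.** Put $X_t^\circ=\sum_j\hat\psi_je^\circ_{t-j}$ and compute $T_n^\circ$ from $X_1^\circ,\dots,X_n^\circ$ with $\mu=0$.

**Remark 1.** (i) The two probabilities in Step 3 sum to $1/(m_4-m_3^2)\le1/2$, and the first four moments of $\xi_i^\circ$ are $0,1,m_3,m_4$. Thus $e^\circ$ is white noise. The process $X^\circ$ has the autocovariances given by $\hat s$, and its standardized long-run cumulants are $\hat\rho_3,\hat\rho_4$. Matching a fourth moment by auxiliary variables is also the idea of [17].

(ii) As in [20], Step 4 corrects only a projection, here the block means, and keeps the remainder. Correcting each innovation separately can be impossible. A symmetric two-state Markov chain on $\{\pm1\}$ with positive autocorrelation has $\rho_4=\sigma^{-2}-3\sigma^2<-2$, and no random variable has such an excess kurtosis.

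## 4. Validity of the Approximations

### 4.1. Assumptions and basic lemmas

Dependence is measured as in Wu [25].

**Assumption 1.** For some $p>4$, $a>1+1/p$ and $K\ge1$, we have $Y_t\in L^p$, and the coefficients $\delta(j)=\max_t\|\Delta_{t+j}Y_t\|_p$ satisfy
$$\sum_{|j|\ge\ell}\delta(j)\le K(1+\ell)^{-a},\qquad \ell\ge0 .$$

For a linear process whose innovations have $p$ moments, this is a summability condition on the coefficients. We fix
$$\vartheta=\min\Big\{\frac12,\frac{p-4}2,\frac{a-1}2\Big\},\qquad \eta=\min\Big\{\frac\vartheta{46},\frac{a-1-1/p}{a+3}\Big\},\qquad m=\Big\lceil\frac{192}\eta\Big\rceil .\tag{4.1}$$

**Assumption 2.** $\|B\|_{\mathcal L}\le K$, $|\beta|\le K$ and $\lambda_m(\Sigma,\Sigma)\ge1/K$.

Nothing is assumed about the remaining eigenvalues. In Lemmas 4.1 and 4.2, in Theorem 4.3 and in their proofs, constants depend only on $(p,a,K)$.

For a centered random element $V$, let $Z_V$ be centered Gaussian with the same covariance. Define
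$$\operatorname{Rem}(V,f)=Ef(V)-E\big(1+\mathcal D_3+\mathcal D_4+\tfrac12\mathcal D_3^2\big)f(Z_V),$$
where the $\mathcal D_j$ are formed from the cumulants of $V$.

**Lemma 4.1.** *Under Assumption 1,*
$$|\operatorname{Rem}(S,f)|\le Cn^{-1-\vartheta}\|f\|_{(22)}.$$
*For $j=2,3,4$ and every power of two $\ell\le n$,*
$$|\kappa_j(S)|\le Cn^{1-j/2},\qquad|\kappa_j(S)-\kappa_j(S^{[\ell]})|\le Cn^{1-j/2}\ell^{1-a}.$$

The next lemma is a version of the multiplicative inequality of [2] for dependent data.

**Lemma 4.2.** *Suppose Assumptions 1 and 2 hold. There are constants $\theta\in(0,1/4)$, $C_1\ge1$ and $n_0$ with the following property. For $n\ge n_0$ put $N=\lceil n^\eta\rceil$ and $\ell=\lfloor\theta n/N\rfloor$. There is a finite family of integer intervals, at mutual distances greater than $4\ell$, such that*
$$\varphi(\tau)=E\big(\exp\{i\tau nQ(S^{[\ell]})\}\mid\mathcal F\big),$$
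*where $\mathcal F$ is generated by the innovations outside these intervals, satisfies*
$$|\varphi(\tau_1)\varphi(\tau_2)|\le C_1\Big(\frac1{n|\tau_1-\tau_2|}+|\tau_1-\tau_2|+N^{-1/4}\Big)^{m/8}\quad\text{for all }\tau_1\ne\tau_2\tag{4.2}$$
*with probability at least $1-n^{-2}$. The family can be chosen to contain any prescribed set of at most $N$ singletons whose mutual distances exceed $4\ell$.*

### 4.2. Approximation errors for quadratic forms

**Theorem 4.3.** *Under Assumptions 1 and 2,*
$$\sup_x\big|P(Q(S)\le x)-F_0(x)-F_1(x)\big|\le\frac Cn,\qquad \sup_x|F_1(x)|\le\frac C{\sqrt n}.$$
*In particular, if $\beta=0$, then*
$$\sup_x|P(Q(S)\le x)-P(Q(Z)\le x)|\le C/n .$$

**Corollary 4.4.** *Let $Y_t$ be stationary and satisfy Assumption 1. Suppose that its long-run covariance operator $\Lambda$ has infinite rank, or rank at least $m$. Let $Z_\Lambda$ be centered Gaussian with covariance $\Lambda$. Then*
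$$\sup_x\big|P(|S|\le x)-P(|Z_\Lambda|\le x)\big|=O(1/n).$$
*For balls with any other fixed center the error is $O(n^{-1/2})$.*

**Remark 2.** The rate is optimal. If the $Y_t$ are i.i.d., symmetric and take values among the signed vectors of an orthonormal basis, then $|S|^2\in n^{-1}\mathbb Z$. Its distribution function therefore has a jump of order at least $1/n$.

The condition on $a$ cannot be relaxed to any $a<1$. For the Gaussian process $Y_t=\sum_{j\ge0}(1+j)^{-1-a}\varepsilon_{t-j}$ with $0<a<1$, one has $\Sigma=(1-c_n)\Lambda$ with $c_n\asymp n^{-a}$.

To identify the term of order $1/n$, lattice effects must be excluded. Consider a sequence of arrays with fixed $\mathcal H,p,a,K$. Call $u\in\mathcal H$ *accessible* if, for every $\epsilon>0$,
$$\liminf_{n}\frac1n\sum_{i=1}^nP(|\Delta_iW-u|<\epsilon)>0 .$$

**Assumption 3.** $B=B_n\to B_\infty$ in operator norm. There are accessible $u,u_1,u_2$ such that $\langle B_\infty u,u_1\rangle$ and $\langle B_\infty u,u_2\rangle$ are linearly independent over $\mathbb Q$.

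This plays the role of irrationality of the form in [4]. It permits discrete observations.

**Theorem 4.5.** *Under Assumptions 1–3,*
$$\sup_x\big|P(Q(S)\le x)-F_0(x)-F_1(x)-F_2(x)\big|=o(1/n).$$

### 4.3. Fixed-b tests and bootstrap accuracy

**Assumption 4.** In Example 2, $X_t-\mu$ satisfies Assumption 1 and $\sigma^2>0$. The kernel $k$ is even, positive definite, Lipschitz and integrable, with $k(0)=1$.

The Bartlett, Parzen and quadratic spectral kernels qualify. Assumptions 2 and 3 will be shown to hold automatically.

Let $M_j=\int_0^1A(s)^{\otimes j}ds$, and let $Z_*$ be centered Gaussian with covariance $M_2$. With $f_t(z)=\exp\{it\langle B_yz,z\rangle\}$ and $y=x^{-2}$, define
$$q_4(x)=\frac i{48\pi}\int ED^4f_t(Z_*)[M_4]\frac{dt}t,\qquad q_3(x)=\frac i{144\pi}\int ED^6f_t(Z_*)[M_3\otimes M_3]\frac{dt}t .$$
These functions depend only on $k$ and $b$. Let $T_n^G$ be the statistic $T_n$ for a Gaussian process with the mean and autocovariances of $X$. Write $P^\circ$ for bootstrap probability.

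**Theorem 4.6.** *Under Assumption 4, the limits $\rho_3,\rho_4$ exist. For every $x_0>0$, the following hold uniformly in $x\ge x_0$.*

(i) $P(|T_n|\le x)=P(|T_\infty|\le x)+O(1/n)$.

(ii) $P(|T_n|\le x)=P(|T_n^G|\le x)+n^{-1}\{\rho_4q_4(x)+\rho_3^2q_3(x)\}+o(1/n)$.

(iii) *If the spectral density of $X$ is strictly positive, then*
$$P^\circ(|T_n^\circ|\le x)=P(|T_n|\le x)+o_P(1/n).$$

By (ii), every Gaussian term of order $1/n$ reappears for non-Gaussian data, as conjectured in [26]. The only additions are the two displayed cumulant terms.

## 5. Practical Issues and Limitations

Theorem 4.6(i) justifies the usual fixed-$b$ critical values, with their Gaussian order of accuracy, for skewed, nonlinear or count data. The restriction $x\ge x_0$ does not affect testing. It is needed because, for lattice data, $P(\bar X=\mu)$ can be of order $n^{-1/2}$.

The number $m$ in (4.1) is large and has not been optimized. This is immaterial for forms of infinite rank. However, we do not recover the dimension five or the exact four moments known for independent data [11], and variance estimators with a small fixed number of basis functions are not covered. One-sided tests and Wald tests of several restrictions are not of the form (2.1) and are not treated. The choice of $L$ in Section 3.3 is sufficient for the theory, and no finite sample optimality is claimed.

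## 6. Supplementary Material

### 6.1. Auxiliary lemmas

**Lemma 6.1.** *Under Assumption 1, for $J\subset\{1,\dots,n\}$, finite $I\subset\mathbb Z$ and $\ell\ge0$,*
$$\Big\|\sum_{t\in J}Y_t^{[\ell]}\Big\|_p\le C|J|^{1/2},\qquad\Big\|\sum_{t\in J}(Y_t-Y_t^{[\ell]})\Big\|_p\le C|J|^{1/2}(1+\ell)^{-a},$$
$$\big\|W^{[\ell]}-E(W^{[\ell]}\mid\varepsilon_i,\,i\notin I)\big\|_p\le C|I|^{1/2}.$$

*Proof.* Adding $\varepsilon_i$ to the conditioning variables changes a conditional expectation of $V$ by at most $\|\Delta_iV\|_p$ in $L^p$. For $Y_t$, reveal the innovations in the order $t,t+1,t-1,t+2,\dots$. For fixed $j$, the increments due to $\varepsilon_{t+j}$ are martingale differences in $t$, forward if $j\ge0$ and backward if $j<0$. By Burkholder's inequality in Hilbert space, their sum over $J$ has norm at most $C|J|^{1/2}\delta(j)$. Summing over $j$ gives the first two bounds.

For the third, reveal $\varepsilon_i$, $i\in I$, one at a time and use $\|\Delta_iW^{[\ell]}\|_p\le K$. ∎

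Put $q=4+2\vartheta\le\min(p,5)$. An array $\xi_1,\dots,\xi_\nu$ is *one-dependent* if subfamilies whose index sets are at distance at least two are independent. It is *regular* if it is also centered and $\|\xi_i\|_q\le C\nu^{-1/2}$.

**Lemma 6.2.** *Let $V=\sum_i\xi_i$ be the sum of a regular array, and let $j\in\{2,3,4\}$.*

(i) $|\operatorname{Rem}(V,f)|\le C\nu^{-1-\vartheta}\|f\|_{(18)}$ *and* $|\kappa_j(V)|\le C\nu^{1-j/2}$.

(ii) *Let $V'=\sum_i\xi_i'$ be another such sum. Suppose that the pairs $(\xi_i,\xi_i')$ are one-dependent and $\|\xi_i-\xi_i'\|_q\le C\epsilon\nu^{-1/2}$. Then*
$$|\operatorname{Rem}(V,f)-\operatorname{Rem}(V',f)|\le C\epsilon\nu^{-1-\vartheta}\|f\|_{(22)},\qquad|\kappa_j(V)-\kappa_j(V')|\le C\epsilon\nu^{1-j/2}.$$

*Proof.* We use two paths $V_s=\sum_i\xi_i(s)$. For (i), let $\xi_i(s)=\xi_i\sin s+G_i\cos s$, $0\le s\le\pi/2$, where $(G_i)$ is an independent Gaussian array with the same covariances. Set $\epsilon=1$ in this case. For (ii), interpolate linearly.

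A dot denotes the derivative in $s$. On both paths the pairs $(\xi_i(s),\dot\xi_i(s))$ are one-dependent and $\|\dot\xi_i\|_q\le C\epsilon\nu^{-1/2}$. Only $O(\nu)$ joint cumulants of order $j$ are nonzero. Hence
$$|\kappa_j(V_s)|\le C\nu^{1-j/2},\qquad|\dot\kappa_j(V_s)|\le C\epsilon\nu^{1-j/2},\tag{6.1}$$
which proves the cumulant bounds.

We claim that, with $\dot{\mathcal D}_jf=D^jf[\dot\kappa_j]/j!$,
$$\frac d{ds}Ef(V_s)=\sum_{j=2}^4E\dot{\mathcal D}_jf(V_s)+O\big(\epsilon\nu^{-1-\vartheta}H_f\big).\tag{6.2}$$
Here $H_f\le2\|f\|_{(5)}$ is the Hölder seminorm of order $q-4$ of $D^4f$.

Fix $i$. Let $P$ be a centered random tensor of order $j\le4$ that depends only on pairs with index within distance $r-1$ of $i$. Put $\Xi=\sum_{|l-i|\le r}\xi_l(s)$. By independence, $ED^jf(V_s-\Xi)[P]=0$. Taylor expansion around $V_s$ gives
$$ED^jf(V_s)[P]=-\sum_{h=1}^{4-j}\frac{(-1)^h}{h!}ED^{j+h}f(V_s)[P\otimes\Xi^{\otimes h}]+O\big(H_f\,E|P||\Xi|^{q-j}\big).$$
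Start with $P=\dot\xi_i$ and $j=r=1$. Split every tensor on the right into its mean and a centered part, and apply the identity to the centered part with $r+1$. The order increases each time, so the process stops after at most four rounds.

Every tensor of order $j$ that occurs satisfies $\|P\|_{q/j}\le C\epsilon\nu^{-j/2}$. By Hölder's inequality, each remainder is $O(\epsilon\nu^{-q/2}H_f)$. Summing over $i$ gives (6.2), with certain tensors $c_j$, independent of $f$, in place of $\dot\kappa_j/j!$.

For polynomials $f$ of degree at most four, this formula is exact because $H_f=0$. Formula (6.2) is exact for them too, by differentiation of the moment–cumulant relations. Taking homogeneous polynomials of degrees two, three and four in turn shows that $c_j$ and $\dot\kappa_j/j!$ agree on bounded symmetric forms. This proves (6.2).

Gaussian interpolation gives $\frac d{ds}Ef(Z_{V_s})=E\dot{\mathcal D}_2f(Z_{V_s})$. Differentiating the definition of $\operatorname{Rem}$, we obtain
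$$\frac d{ds}\operatorname{Rem}(V_s,f)=\sum_{j=2}^4\operatorname{Rem}(V_s,\dot{\mathcal D}_jf)+O\big(\epsilon\nu^{-1-\vartheta}\|f\|_{(10)}\big).\tag{6.3}$$
Indeed, the Gaussian terms that do not cancel are those of
$$\big(\mathcal D_4+\tfrac12\mathcal D_3^2\big)\dot{\mathcal D}_3+\big(\mathcal D_3+\mathcal D_4+\tfrac12\mathcal D_3^2\big)\dot{\mathcal D}_4 ,$$
and by (6.1) they are $O(\epsilon\nu^{-3/2}\|f\|_{(10)})$.

On the first path, $\dot{\mathcal D}_2=0$ and $\operatorname{Rem}(V_0,f)=0$. Start from the trivial bound $|\operatorname{Rem}(V_s,f)|\le C\|f\|_{(6)}$ and integrate (6.3) three times. This gives successively the bounds $C\nu^{-1/2}\|f\|_{(10)}$, $C\nu^{-1}\|f\|_{(14)}$ and $C\nu^{-1-\vartheta}\|f\|_{(18)}$, which proves (i). On the second path, inserting (i) and (6.1) into (6.3) proves (ii). ∎

**Lemma 6.3.** *Suppose that $\operatorname{tr}\Sigma\le C$ and Assumption 2 holds. For $0\le j\le6$ and a tensor $P$ of order $j$, the function $H(t)=ED^jf_t(Z)[P]$ satisfies*
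$$|H(t)|+|H'(t)|\le C|P|(1+|t|)^{6-m/2}.$$
*If $j\ge1$, then $H(0)=0$ and $\int|H(t)/t|\,dt\le C|P|$. If $\Sigma'$ satisfies the same conditions and $Z'$ is the corresponding Gaussian element, then*
$$\sup_x|P(Q(Z)\le x)-P(Q(Z')\le x)|\le C\|\Sigma-\Sigma'\|_N.\tag{6.4}$$

*Proof.* It suffices to treat a tensor product of unit vectors. Then $D^jf_t(x)[P]$ and its derivative in $t$ equal $f_t(x)$ times polynomials in $x$ of degree at most eight, with coefficients $O((1+|t|)^6)$.

Write $Z=(Z_1+\dots+Z_9)/3$ with independent copies $Z_l$, and expand the polynomial. Each term omits some $Z_l$, over which we integrate first. If $\alpha_i$ are the eigenvalues of $\Sigma^{1/2}B\Sigma^{1/2}$, the Gaussian integral gives
$$\sup_z|Ef_t(z+Z_l/3)|\le\prod_i(1+4t^2\alpha_i^2/81)^{-1/4}\le C(1+|t|)^{-m/2}.$$
This proves the bounds on $H$, since $f_0$ is constant.

By monotonicity of (3.1), Assumption 2 holds with $2K$ on the segment from $\Sigma$ to $\Sigma'$. Gaussian interpolation, the case $j=2$ and Fourier inversion give (6.4). ∎

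The next lemma uses the symmetrization inequality of [9]. Let $s_i$ be independent fair signs, let $U=\sum_is_iu_i$, and let $\tilde s_j=s_j-s_j'$ with independent copies $s_j'$. For disjoint index sets $\mathcal P,\mathcal R$ and any $z\in\mathcal H$,
$$\big|Ee^{i\{x\langle BU,U\rangle+\langle z,U\rangle\}}\big|^2\le E\prod_{i\in\mathcal P}\Big|\cos\Big(2x\sum_{j\in\mathcal R}\tilde s_j\langle Bu_i,u_j\rangle\Big)\Big|.\tag{6.5}$$
To see this, fix the signs outside $\mathcal P\cup\mathcal R$ and apply the Cauchy–Schwarz inequality in the signs of $\mathcal P$. Expand the square using two copies of the signs of $\mathcal R$. Then integrate over the signs of $\mathcal P$.

**Lemma 6.4.** *Let $\|B\|_{\mathcal L}\le K$ and $|u_1|,\dots,|u_N|\le M$. Suppose that $\widehat\Sigma=N^{-1}\sum_iu_i\otimes u_i$ satisfies $\lambda_m(\widehat\Sigma,\widehat\Sigma)\ge1/(10K)$. Then, for $x\neq0$,*
$$\sup_z\big|Ee^{i\{x\langle BU,U\rangle+\langle z,U\rangle\}}\big|\le C\Big(\frac1{N|x|}+|x|\Big)^{m/8},$$
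*where $C$ depends only on $K,M,m$.*

*Proof.* Put $r=\lfloor1/(4KM^2|x|)\rfloor$. We may assume $r_0\le r\le N/r_0$ for a large constant $r_0$, since the bound is trivial otherwise.

The average of $u_i\otimes u_i$ over a random subset of size $r$ has mean squared Hilbert–Schmidt distance at most $M^4/r$ from $\widehat\Sigma$. Hence there is a set $\mathcal R$ of size $r$, with complement $\mathcal P$, such that both averages $\widehat\Sigma_{\mathcal R}$ and $\widehat\Sigma_{\mathcal P}$ are within $Cr_0^{-1/2}$ of $\widehat\Sigma$. By continuity of (3.1), the matrix $w=(\langle Bu_i,u_j\rangle)_{i\in\mathcal P,j\in\mathcal R}$ satisfies
$$\lambda_m(w)=\sqrt{|\mathcal P|r}\ \lambda_m(\widehat\Sigma_{\mathcal P},\widehat\Sigma_{\mathcal R})\ge c\sqrt{Nr}.$$

Split $w$ into its leading $m$ singular directions and the remainder. Let the rows of $\Pi$ be the leading right singular vectors. The two parts have orthogonal ranges, so $|wz|\ge\lambda_m(w)|\Pi z|$ for all $z\in\mathbb R^{\mathcal R}$. In particular, the columns of $\Pi$ satisfy $|\Pi_j|\le Cr^{-1/2}$.

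By the choice of $r$, every cosine in (6.5) has an argument $\omega$ with $|\omega|\le1$, and then $\cos\omega\le e^{-\omega^2/2}$. So the right side of (6.5) is at most
$$Ee^{-2x^2|w\tilde s|^2}\le Ee^{-\alpha^2|\Pi\tilde s|^2/2},\qquad\alpha^2=\min\{c'N/r,\sqrt r\}.$$
With $G$ standard Gaussian in $\mathbb R^m$, the last expectation equals $E\prod_j\cos^2(\alpha\langle G,\Pi_j\rangle)$. If $|G|\le c''r^{1/4}$, the product is at most $e^{-\alpha^2|G|^2}$, because $\sum_j\langle G,\Pi_j\rangle^2=|G|^2$. The expectation is therefore at most
$$\alpha^{-m}+P(|G|>c''r^{1/4})\le C(r/N+1/r)^{m/4}.$$
Taking square roots completes the proof. ∎

**Lemma 6.5.** *Let $\varphi$ be a characteristic function satisfying (4.2). For $1\le\Theta\le n$,*
$$\int_{N/n}^\Theta|\varphi(\tau)|\frac{d\tau}\tau\le\frac{C\Theta}n\sup_{N/n\le\tau\le\Theta}|\varphi(\tau)|^{1/2}+\frac C{n^2}.$$

*Proof.* For a level $z\in(0,1]$ put $\omega=(z^2/C_1)^{8/m}/3$. Levels with $\omega\le N^{-1/4}$ satisfy $z\le CN^{-m/64}\le Cn^{-3}$. They contribute $O(n^{-2})$ to the integral.

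For any other level, (4.2) shows that two points of $\{|\varphi|\ge z\}$ are at distance less than $1/(n\omega)$ or greater than $\omega$. This set contains $0$, and $N/n\ge1/(n\omega)$. So its part in $[N/n,\Theta]$ lies in $[\omega,\Theta]$.

Cover $[\omega,\Theta]$ by at most $\Theta/\omega$ intervals of length $\omega$. In each, the set has diameter at most $1/(n\omega)$. Its measure under $d\tau/\tau$ is thus at most
$$\Theta/(n\omega^3)\le C\Theta z^{-48/m}/n\le C\Theta z^{-1/2}/n .$$
Integration over $z$ up to the supremum of $|\varphi|$ gives the result. ∎

### 6.2. Proofs of main results

**Proof of Lemma 4.1.** Lemma 6.2(i), with groups of four consecutive indices, gives the bounds for $S^{[1]}$.

Let $\ell$ be a power of two with $2\ell\le n$. Divide $\{1,\dots,n\}$ into $\nu=\lceil n/(4\ell)\rceil$ consecutive groups of length $4\ell$, the last possibly shorter. The group sums of $S^{[\ell]}$ and $S^{[2\ell]}$ are jointly one-dependent. By Lemma 6.1 they satisfy Lemma 6.2(ii) with $\epsilon=\ell^{-a}$. Passing from $S^{[\ell]}$ to $S^{[2\ell]}$ therefore changes $\operatorname{Rem}$ and $\kappa_j$ by at most
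$$C\ell^{-a}(\ell/n)^{1+\vartheta}\|f\|_{(22)}\qquad\text{and}\qquad C\ell^{-a}(\ell/n)^{j/2-1}.$$
For the last value $\ell\in(n/2,n]$, the same bounds hold for the passage to $S$, with $\nu=1$. Since $a>1+\vartheta$, summation over powers of two proves the lemma. ∎

**Proof of Lemma 4.2.** Throughout, $n$ is large. Let $d_j=\min\{\ell,\lfloor\sqrt N\rfloor^j\}$ for $j=0,\dots,J$, where $J=\lceil3/\eta\rceil$. Then $d_0=1$, $d_J=\ell$ and $d_{j+1}\le\sqrt N d_j$.

*Nondegeneracy at every length.* For an interval $I$, let $2U_I$ be $W^{[\ell]}$ minus its value after $\varepsilon_I$ is replaced by $\varepsilon'_I$. Lemma 6.1 gives $\|U_I\|_p\le C|I|^{1/2}$.

Write the Hoeffding decomposition as $W^{[\ell]}=\sum_AW_A$, over nonempty $A\subset[1-\ell,n+\ell]$. Then
$$\operatorname{Cov}(U_I)=\frac12\sum_{A\cap I\ne\emptyset}\operatorname{Cov}(W_A).$$
Let $\mathcal I_j$ be the set of intervals of length $d_j$ that meet $[1-\ell,n+\ell]$. It has between $n$ and $2n$ members, and every $A$ meets at least $d_j$ of them. Hence
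$$\Sigma_j:=\frac1{|\mathcal I_j|}\sum_{I\in\mathcal I_j}\frac{\operatorname{Cov}(U_I)}{d_j}\ \ge\ \frac14\operatorname{Cov}(S^{[\ell]}).$$
Moreover $\operatorname{tr}\Sigma_j\le C$ and $\|\operatorname{Cov}(S^{[\ell]})-\Sigma\|_N\le C\ell^{-a}$. By the properties of (3.1), $\lambda_m(\Sigma_j,\Sigma_j)\ge1/(5K)$. There is thus a constant $\epsilon_0>0$ such that every covariance operator $\widehat\Sigma$ within $2\epsilon_0$ of $\Sigma_j$ has $\lambda_m(\widehat\Sigma,\widehat\Sigma)\ge1/(10K)$.

*Choice of intervals.* Draw $N$ intervals independently and uniformly from each $\mathcal I_j$. Discard every drawn interval that lies within distance $4\ell$ of another drawn interval or of a prescribed singleton. A given interval is discarded with probability at most $10(J+2)\theta$.

Put $u_I=|I|^{-1/2}U_I\mathbf 1\{|U_I|\le M|I|^{1/2}\}$ for retained intervals, and $u_I=0$ for discarded ones. Let $\widehat\Sigma_j=N^{-1}\sum u_I\otimes u_I$, where the sum runs over the $j$-th draw. Let $E_\varepsilon$ denote expectation over the innovations and their copies. Truncation, discarding and sampling give
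$$E\|E_\varepsilon\widehat\Sigma_j-\Sigma_j\|_{HS}\le C\{M^{-2}+(J+2)\theta+N^{-1/2}\}.$$
Take $M$ large and $\theta$ small. Some realization of the draws then has all $J+1$ deviations at most $\epsilon_0$. Fix it. Our family consists of the retained intervals and the prescribed singletons.

Each $U_I$ involves only innovations within distance $2\ell$ of $I$, so the $U_I$ of the family are independent. By the bounded differences inequality, the event
$$\mathcal A=\big\{\|\widehat\Sigma_j-\Sigma_j\|_{HS}\le2\epsilon_0\ \text{ for all }j\big\}$$
satisfies $P(\mathcal A^c)\le Ce^{-cN}$.

*The exchange argument.* No $Y_t^{[\ell]}$ involves two intervals of the family. Given $\mathcal F$, therefore,
$$W^{[\ell]}=w_0+\sum_Iw_I(\varepsilon_I),\qquad 2U_I=w_I(\varepsilon_I)-w_I(\varepsilon_I').$$
Two conditionally independent copies of $W^{[\ell]}$ are $\overline W\pm\sum_IU_I$, where $\overline W$ is their average. Exchanging $\varepsilon_I$ and $\varepsilon_I'$ preserves the conditional law and $\overline W$, and it reverses the sign of $U_I$. So we may replace $\sum_IU_I$ by $U=\sum_Is_IU_I$, with independent fair signs.

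In $\varphi(\tau_1)\overline{\varphi(\tau_2)}$, the phase is then $(\tau_1-\tau_2)\langle BU,U\rangle$ plus an affine function of $U$ whose coefficients do not involve the signs. Consequently
$$|\varphi(\tau_1)\varphi(\tau_2)|\le E\big(\Psi(\tau_1-\tau_2)\mid\mathcal F\big),\qquad\Psi(\tau)=\sup_z\big|E_se^{i\{\tau\langle BU,U\rangle+\langle z,U\rangle\}}\big|.\tag{6.6}$$

Fixing some of the signs changes only the affine part. Fix all signs except those of the retained, untruncated intervals of the $j$-th draw. On $\mathcal A$, Lemma 6.4 with $x=d_j\tau$ gives
$$\Psi(\tau)\le C\min_j\Big(\frac1{Nd_j|\tau|}+d_j|\tau|\Big)^{m/8}.$$
If $|\tau|\ge N^{-1/4}$, take $j=0$. Otherwise take the largest $j$ with $d_j|\tau|\le N^{-1/4}$. If $j<J$, then $d_j|\tau|>N^{-3/4}$, and if $j=J$, then $Nd_j\ge cn$. In every case the bracket is at most $C\{1/(n|\tau|)+|\tau|+N^{-1/4}\}$.

Finally, Markov's inequality gives $P(\mathcal A^c\mid\mathcal F)\le N^{-m/32}$ with probability at least $1-n^{-2}$. Together with (6.6), this proves (4.2). ∎

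**Proof of Theorem 4.3.** Put $F=F_0+F_1+F_2$ and $\widehat F=\widehat F_0+\widehat F_1+\widehat F_2$. Lemmas 4.1 and 6.3 give $\sup_x|F_j(x)|\le Cn^{-j/2}$ for $j=1,2$. They also show that $\widehat F$ is integrable and that $\widehat F$ and $\widehat F'$ are square integrable. Thus $F'$ is bounded by $C$ and integrable. We may assume that $n$ is large. Take $N$, $\ell$ and $\varphi$ from Lemma 4.2.

Let $\chi(x)=\chi_0(|x|^2/N^2)$, where $\chi_0$ is smooth, takes values in $[0,1]$, equals one on $[0,1]$ and vanishes on $[4,\infty)$. All moments of $|Z|$ are bounded, so the Gaussian terms supported on $\{|Z|\ge N\}$ that appear below are $O(n^{-2})$. Lemma 4.1 applied to $1-\chi$ gives
$$P(|S|>2N)\le Cn^{-1-\vartheta}.\tag{6.7}$$

For $|t|\le N$ we have $\|\chi f_t\|_{(22)}\le CN^{44}$. Also $E|Q(S)-Q(S^{[\ell]})|\le C\ell^{-a}$. Hence
$$|Ef_t(S^{[\ell]})-\widehat F(t)|\le C\big(N^{44}n^{-1-\vartheta}+N^{1+a}n^{-a}\big),\qquad|t|\le N.$$
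The left side is also at most $C|t|$, which we use for $|t|\le n^{-2}$. By (4.1), its integral against $dt/|t|$ over $|t|\le N$ is $O(n^{-1-\eta})$.

By Lemma 6.3, $\int_{|t|\ge N}|\widehat F(t)/t|\,dt=O(n^{-2})$. For $N\le|t|\le n\Theta$ we use $|Ef_t(S^{[\ell]})|\le E|\varphi(t/n)|$, together with Lemmas 4.2 and 6.5.

Esseen's smoothing inequality [7, Section XVI.3] bounds the Kolmogorov distance by a constant times
$$\int_{|t|\le n\Theta}|Ef_t(S^{[\ell]})-\widehat F(t)|\frac{dt}{|t|}+\frac{\sup|F'|}{n\Theta}.$$
For $1\le\Theta\le n$ we obtain
$$\sup_x|P(Q(S^{[\ell]})\le x)-F(x)|\le\frac Cn\Big\{n^{-\eta}+\frac1\Theta+\Theta\,E\sup_{N/n\le\tau\le\Theta}|\varphi(\tau)|^{1/2}\Big\}.\tag{6.8}$$

It remains to return to $S$. By Lemma 6.1 and (4.1),
$$P\big(|S-S^{[\ell]}|>1/(nN^2)\big)\le C(n^{1-a}N^{2+a})^p\le Cn^{-1-\eta}.$$
With (6.7), this shows that $|Q(S)-Q(S^{[\ell]})|\le C/(nN)$ outside an event of probability $O(n^{-1-\eta})$. Since $F'$ is bounded, (6.8) also holds with $S$ in place of $S^{[\ell]}$. Taking $\Theta=1$ and using $|F_2|\le C/n$ proves the theorem. ∎

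**Proof of Corollary 4.4.** Martingale decomposition gives $\|\operatorname{Cov}(Y_h,Y_0)\|_N\le\sum_j\delta(j)\delta(j-h)$. Hence
$$\sum_h(1+|h|)^{a'}\|\operatorname{Cov}(Y_h,Y_0)\|_N<\infty\qquad\text{for }0\le a'<a.\tag{6.9}$$
In particular $\|\Sigma-\Lambda\|_N=O(1/n)$. So Assumption 2 holds for large $n$ and a suitable $K$, with $B=\mathrm{Id}$ and $\beta$ equal to $-2$ times the center. Apply Theorem 4.3 and (6.4). ∎

**Proof of Theorem 4.5.** Fix $\Theta\ge1$ and an integer $r$. Put $\alpha_j=\langle B_\infty u,u_j\rangle/4$. Let $R_1,R_2$ be independent sums of $r$ independent copies of $\tilde s_1$, and define
$$H_l(\tau)=E\big|\cos\{2\tau(\alpha_1R_1+\alpha_2R_2)\}\big|^l.$$
For $\tau\ne0$, the integer pairs at which the cosine has modulus one lie on a single line. Otherwise both $\tau\alpha_1$ and $\tau\alpha_2$ would belong to $\pi\mathbb Q$, contrary to Assumption 3. Therefore $H_l(\tau)$ decreases, as $l\to\infty$, to a limit of at most $\max_zP(R_1=z)\le r^{-1/2}$. By compactness, there is an $l$ with $H_l\le2r^{-1/2}$ on $[1/\Theta,\Theta]$.

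By (6.5) and continuity, there is an $\epsilon>0$ with the following property for large $n$. Suppose the family of Lemma 4.2 contains three disjoint groups of $l$, $r$ and $r$ singletons whose values $2U_I$ lie within $2\epsilon$ of $u$, $u_1$ and $u_2$, respectively. Then $\Psi^2\le3r^{-1/2}$ on $[1/\Theta,\Theta]$.

For a singleton, $2U_{\{i\}}=\Delta_iW^{[\ell]}$. Uniformly in $i$,
$$\|\Delta_i(W-W^{[\ell]})\|_p\le\sum_j\min\{2\delta(j),C\ell^{-a}\}\to0.$$
By accessibility there is $\pi_0>0$ such that, for each target and all large $n$, at least $\pi_0n$ sites have $2U_{\{i\}}$ within $2\epsilon$ of the target with probability at least $\pi_0$.

Since $\ell=o(n)$, we can prescribe any fixed number of such sites for each target, at mutual distances greater than $4\ell$. The corresponding events are independent. If enough sites are prescribed, the three groups exist with probability at least $1-1/r$. By (6.6) with $\tau_2=0$,
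$$E\sup_{1/\Theta\le\tau\le\Theta}|\varphi(\tau)|\le Cr^{-1/4}.$$
On $[N/n,1/\Theta]$, inequality (4.2) gives $|\varphi|\le C(1/\Theta+2N^{-1/4})^{m/8}$. So (6.8), for $S$, yields
$$\limsup_n\ n\sup_x|P(Q(S)\le x)-F(x)|\le C\big(\Theta^{-1}+\Theta^{1-m/16}+\Theta r^{-1/8}\big).$$
Here $C$ does not depend on $r$ or $\Theta$. Let $r\to\infty$ and then $\Theta\to\infty$. ∎

**Proof of Theorem 4.6.** We may take $\mu=0$. To cover the bootstrap, we prove (ii) for sequences of centered, covariance stationary processes $X^{(n)}$ with the following properties.

- They satisfy Assumption 1 uniformly.
- They have a common period $r$: $X_{t+r}^{(n)}$ is obtained from $X_t^{(n)}$ by shifting the innovations by $r$.
- For each $t$, $X_t^{(n)}\to X_t$ in $L^p$, and the limit has positive long-run variance.

The constants $\rho_j$ then refer to the limit. The long-run variances converge by the uniform version of (6.9). For uniformity in $x$, it suffices to consider $y=y_n\to y_\infty\in[0,x_0^{-2}]$ in (2.1).

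*Covariances.* If $D$ is an even sequence with $\sum_hD(h)=0$, then
$$\sum_{s,t=1}^nD(s-t)A_{n,s}\otimes A_{n,t}=-\frac12\sum_{s,t=1}^nD(s-t)(A_{n,s}-A_{n,t})^{\otimes2}+\sum_{t=1}^n\Big(\sum_{s=1}^nD(s-t)\Big)A_{n,t}^{\otimes2}.$$
Since $k$ is Lipschitz, $|A_{n,s}-A_{n,t}|^2\le C|s-t|/n$. Hence
$$\Big\|\frac1n\sum_{s,t=1}^nD(s-t)A_{n,s}\otimes A_{n,t}\Big\|_N\le\frac Cn\sum_h|h||D(h)|.\tag{6.10}$$
With $D(h)=\gamma(h)/\sigma^2-\mathbf 1\{h=0\}$, this shows that $\Sigma$ is within $O(1/n)$ of its value for white noise. In particular, $\Sigma\to M_2$ in nuclear norm.

*Assumption 2.* Let $k^*$ be the doubly centered version of $k((s-t)/b)$ on $[0,1]^2$. The nonzero eigenvalues of $M_2^{1/2}B_yM_2^{1/2}$ are those of the integral operator with kernel $y-k^*(s,t)$. This kernel differs from $-k((s-t)/b)$ by one of rank at most two.

The operator with kernel $k((s-t)/b)$ is injective. Indeed, the Fourier transform of $k$ is nonnegative and is positive on an interval, while that of a function supported in $[0,1]$ is entire. So its $(m+2)$-th eigenvalue is positive. Assumption 2 follows for large $n$, uniformly in $y$.

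*Assumption 3.* Put $\zeta_i=\sum_t\Delta_iX_t$. The Efron–Stein inequality gives $r^{-1}\sum_{i=1}^rE\zeta_i^2\ge2\sigma^2$. So for some residue class modulo $r$, the support of $\zeta_i$ contains a point $z\ne0$.

For $i/n$ in a compact subset of $(0,1)$, we have $\Delta_iW=\zeta_iA(i/n)/\sigma+o(1)$ in $L^p$, uniformly. Hence $zA(s)/\sigma$ is accessible for every $s$. Choose $s$ with $k^*(s,s)>0$. Since $\int k^*(s,t)dt=0$, the continuous function
$$t\mapsto\langle B_{y_\infty}A(s),A(t)\rangle=y_\infty-k^*(s,t)$$
is not constant. It therefore takes two values that are linearly independent over $\mathbb Q$.

*Part (ii).* Fix a power of two $\ell$, and let $j\in\{3,4\}$. Only index sets of diameter at most $6\ell$ contribute to $\kappa_j(S^{[\ell]})$. By uniform continuity of $A$, $n^{j/2-1}\kappa_j(S^{[\ell]})$ converges to $\rho_j^{[\ell]}M_j$, where the scalar $\rho_j^{[\ell]}$ does not depend on the weights.

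By Lemma 4.1, replacing $S^{[\ell]}$ by $S$ costs $O(\ell^{1-a})$, uniformly in $n$. Constant weights show that $\rho_j$ exists and equals $\lim_\ell\rho_j^{[\ell]}$. Thus $n^{j/2-1}\kappa_j(S)\to\rho_jM_j$.

Dominated convergence in (2.2), justified by Lemma 6.3, now gives $nF_2(0)=\rho_4q_4(x)+\rho_3^2q_3(x)+o(1)$. Moreover $F_1=0$ and $F_0(0)=P(|T_n^G|\le x)$. Theorem 4.5 proves (ii).

*Part (i).* The functions $q_3,q_4$ are bounded on $[x_0,\infty)$ by Lemma 6.3. By (ii), (6.4) and (6.10), it suffices to treat Gaussian white noise. Realize it as $X_t=\sqrt n\{\mathbb B(t/n)-\mathbb B((t-1)/n)\}$. Both $v_n$ and $v$ are then independent of $\mathbb B(1)$.

The variable $v$ equals $\int k^*(s,s)ds$ plus the double Wiener–Itô integral of $k^*$. The same holds for $v_n$, with a step kernel that is uniformly within $O(1/n)$ of $k^*$. Hence $\|v_n-v\|_2=O(1/n)$. By Assumption 2 at $y=0$, both variables dominate a fixed multiple of a $\chi^2_m$ variable, so their reciprocals are bounded in $L^2$. With $\Phi$ the standard normal distribution function, (i) follows from
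$$\sup_x|\Phi(x\sqrt{v_n})-\Phi(x\sqrt v)|\le C|v_n-v|/\min(v_n,v).$$

*Part (iii).* Let $V_t$ be $X_tX_{t+h}$, or $(X_t+\dots+X_{t+L-1})^j$ with $j\le4$. Hölder's inequality gives $\sum_i\|\Delta_iV_0\|_{q/4}\le CL^4$. Martingale decomposition and Burkholder's inequality then give
$$\Big\|\frac1n\sum_{t=1}^n(V_t-EV_t)\Big\|_{q/4}\le CL^4n^{4/q-1}.$$
Also $\bar X=O_P(n^{-1/2})$. Fix $a'\in(1+1/p,a)$. Since $L=\lceil\log n\rceil$, these bounds and (6.9) yield, in probability,
$$\hat\rho_j\to\rho_j,\qquad\sum_h(1+|h|)^{a'}\big|\hat\gamma(h)\mathbf 1\{|h|\le L\}-\gamma(h)\big|\to0.\tag{6.11}$$

By the subsequence principle, it suffices to treat deterministic sequences of estimates satisfying (6.11). The block length $r$ is then bounded, and along a further subsequence it is constant.

In the Wiener algebra with weight $(1+|h|)^{a'}$, the square root is continuous at strictly positive functions, by the holomorphic functional calculus. So $\hat\psi$ converges in the corresponding weighted $\ell^1$ norm.

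Take as bootstrap innovations the pairs formed by $e_t$ and an independent uniform variable. Generate $\xi_i^\circ$ by the quantile transform of the first uniform variable in its block. The processes $X^\circ$ then satisfy Assumption 1 uniformly, with exponent $a'$. They have period $r$ and converge in $L^p$. By Remark 1, the limit has long-run variance $\sigma^2$ and standardized long-run cumulants $\rho_3,\rho_4$.

Part (ii) therefore applies to both $X$ and $X^\circ$, with the same non-Gaussian terms. Their Gaussian terms differ by $o(1/n)$. This follows from (6.4), (6.11) and (6.10), applied to the difference of the two autocovariance sequences, each divided by its sum. This proves (iii). ∎
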